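\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\PBr}{\mathrm{PBr}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\OConf}{\mathrm{OConf}}
\newcommand{\CHur}{\mathrm{CHur}}
\newcommand{\OCHur}{\mathrm{OCHur}}
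\newcommand{\gen}{\mathrm{gen}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{The homology of Hurwitz spaces with arbitrary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group generated by a conjugacy class. We show that, after inverting $|G|$, each component of the associated Hurwitz space of connected covers has the homology of configuration space in a linear range, with coefficients in any local system that is disjoint from the Hurwitz representation on a fixed number of strands. The local system need not be polynomial, unitary, of finite rank, or part of a sequence. A condition on the eigenvalues of one half twist suffices. Ordered Hurwitz spaces are a special case. We deduce that, over $\F_q(t)$ with $q$ large, Cohen--Lenstra moments are uncorrelated with every tame trace function of moderate exponential rank that satisfies the eigenvalue condition.
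\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Recording the branch points of a cover of the line exhibits a Hurwitz space as a finite covering space of configuration space. Over a finite field, the same map sends an extension of $\F_q(t)$ to its conductor, and its fibers encode invariants such as class groups. One expects these invariants to be statistically independent of every unrelated feature of the conductor. Topologically, a feature of the conductor is a local system $W$ on configuration space. Independence then means that Hurwitz space and configuration space have the same low-degree homology with coefficients in $W$. We prove this for an arbitrary local system, under a hypothesis that involves only homological degree zero and a fixed number of strands.

We use the following models. Let $G$ be a nontrivial finite group and let $c$ be a conjugacy class that generates $G$. The Artin generator $\sigma_j$ of the braid group $\Br_n$ acts on $c^n$ by
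\[
\sigma_j(\dots,x_j,x_{j+1},\dots)=(\dots,x_jx_{j+1}x_j^{-1},x_j,\dots).
\]
Let $c^n_\gen\subseteq c^n$ be the set of tuples that generate $G$. The Hurwitz space of connected covers and its ordered version are the homotopy quotients
\[
\CHur_n=c^n_\gen/\!\!/\Br_n,\qquad \OCHur_n=c^n_\gen/\!\!/\PBr_n,
\]
where $\PBr_n$ is the pure braid group. They cover the unordered and ordered configuration spaces $\Conf_n$ and $\OConf_n$ of the plane. Local systems on $\Conf_n$ are the same as $\Br_n$-modules.

Ellenberg--Venkatesh--Westerland \cite[Theorem 6.1]{EVW} proved rational homological stability when $(G,c)$ is \emph{non-splitting}, meaning that $c$ meets each subgroup in at most one conjugacy class of that subgroup. Landesman--Levy \cite{LL1,LL2} found the stable value and removed this hypothesis: after inverting $|G|$, each component of $\CHur_n$ has the homology of $\Conf_n$ in a linear range \cite[Theorem 1.4.2]{LL2}. This is the case of constant $W$.

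Ellenberg asked about the local systems coming from the symmetric group $\Sigma_n$, which record how the conductor factors. Himes--Miller--Wilson \cite{HMW} answered him by proving uniform multiplicity stability for ordered Hurwitz spaces in the non-splitting case. Landesman--Levy \cite[Theorem 1.3.5]{LL3} treated general $(G,c)$, in a range that depends on the irreducible representation. Ellenberg--Shusterman \cite{ES} handled further coefficients built from braided vector spaces, including the exterior powers of the standard representation. In all of these results the coefficients form a structured sequence, with one module for each $n$. We make no assumption of this kind.

Let $Z_n\subseteq\Z[1/|G|][c^n_\gen]$ be the span of the differences $x-gx$, where $x\in c^n_\gen$ and $g\in\Br_n$. We call $Z_n$ the \emph{reduced Hurwitz representation}. Throughout, $\bK$ is a commutative ring in which $|G|$ is invertible.

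\begin{definition}\label{def:disjoint}
Let $W$ be a $\bK[\Br_n]$-module, let $m\le n$, and let $\mathfrak a\subseteq\bK[\Br_m]$ be the annihilator of $W$. We say that $W$ is \emph{disjoint from $(G,c)$ on $m$ strands} if $H_0(\Br_m;Z_m\otimes W')=0$ for every $\bK[\Br_m]/\mathfrak a$-module $W'$.
\end{definition}

If $W$ is finite dimensional over a field of characteristic zero, this says exactly that the restriction of $W$ to $\Br_m$ has no composition factor in common with $Z_m\otimes\bK$ (Lemma \ref{lem:criteria}). The main result is that this local condition in degree zero controls a linear range of degrees.

\begin{theorem}\label{thm:main}
There is a constant $C$, depending only on $G$ and $c$, with the following property. Let $m\ge C$ and let $W$ be any $\bK[\Br_n]$-module that is disjoint from $(G,c)$ on $m$ strands. Then for every component $X$ of $\CHur_n$, the map
\[
H_i(X;W)\longrightarrow H_i(\Conf_n;W)
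\]
is an isomorphism whenever $n\ge (m+C)(i+1)$.
\end{theorem}

Some hypothesis is necessary, since the conclusion fails in degree zero for $W=Z_n\otimes\Q$ whenever $Z_n\ne0$. The theorem concerns a single $n$ and a single module. It does not require any stability or finite generation of the groups $H_i(\Conf_n;W)$.

Disjointness can often be read off from one element of the braid group. Let $e$ be the order of $\sigma_1^2$ acting on $c\times c$. This element conjugates both entries of $(x,y)$ by $xy$, so $e$ divides $|G|$. For example, $e=3$ for the transpositions in any nonabelian symmetric group.

\begin{theorem}\label{thm:eigen}
Let $W$ be a $\bK[\Br_n]$-module annihilated by $p(\sigma_1^2)$, where $p(T)$ and $1+T+\dots+T^{e-1}$ generate the unit ideal of $\bK[T]$. Then $H_i(X;W)\to H_i(\Conf_n;W)$ is an isomorphism for every component $X$ of $\CHur_n$ whenever $n\ge 2C(i+1)$.
\end{theorem}

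For $W$ finite dimensional over a field, the hypothesis says that $\sigma_1^2$ has no eigenvalue $\zeta\neq1$ with $\zeta^e=1$. One range therefore serves for all representations of $\Sigma_n$, all Schur functors of the hyperelliptic symplectic representation, and all tensor products of generic Burau, Jones and Lawrence--Krammer representations. Permutation modules give a statement about covering spaces, which may have infinite degree.

\begin{corollary}\label{cor:covers}
Let $k\geq 1$ be prime to $e$, and let $Y\to\Conf_n$ be any covering space on whose fiber $\sigma_1^{2k}$ acts trivially. For every component $X$ of $\CHur_n$, the map
\[
H_i(X\times_{\Conf_n}Y;\bK)\longrightarrow H_i(Y;\bK)
\]
is an isomorphism whenever $n\ge2C(i+1)$.
\end{corollary}

This applies to the level $k$ congruence subgroup of $\Br_n$, and to the normal closure of $\sigma_1^{2k}$, in a range independent of $k$. The first case, $k=1$, is that of ordered Hurwitz spaces.

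\begin{corollary}\label{cor:ordered}
Let $\nu$ be the number of components of $\CHur_n$ for large $n$. For $n\ge 2C(i+1)$ there is an isomorphism of $\bK[\Sigma_n]$-modules
\[
H_i(\OCHur_n;\bK)\cong H_i(\OConf_n;\bK)^{\oplus\nu}.
\]
In particular, $H_i(\OCHur_n;\Q)$ has uniform multiplicity stability with a linear stable range.
\end{corollary}

This gives the uniformity asked for in \cite[Section 1.3]{LL3} for every generating conjugacy class. In the non-splitting case, summing over the subgroups generated by subsets of $c$ recovers the main theorem of \cite{HMW}.

We now turn to arithmetic. Let $H$ be a finite abelian group of odd order. For a monic squarefree $f\in\F_q[t]$, let $M_H(f)$ be the number of surjections from the class group of $\F_q[t,\sqrt f\,]$ onto $H$. Write $\bE$ for the average over such $f$ of degree $n$. The Cohen--Lenstra moment $\bE[M_H]$ was computed asymptotically for large $q$ in \cite{LL1}. A tame lisse sheaf $\cW$ on $\Conf_n$ over $\F_q$ has a trace function $t_\cW(f)$. It also determines a representation of $\Br_n$, in which $\sigma_1$ is the local monodromy around the discriminant (see Section \ref{sec:arith}).

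\begin{theorem}\label{thm:CL}
There are constants $\delta>0$, $q_0$ and $n_1$, depending only on $H$, with the following property. Let $q\ge q_0$ be prime to $2|H|$ and let $n\ge n_1$ be odd. Let $\cW$ be any tame lisse sheaf on $\Conf_n$ over $\F_q$, pure of weight zero, on which $\sigma_1^2$ has no eigenvalue $\zeta\ne1$ with $\zeta^{|H|}=1$. Then
\[
\bigl|\,\bE[M_H\,t_\cW]-\bE[M_H]\,\bE[t_\cW]\,\bigr|\le \rk(\cW)\,q^{-\delta n}.
\]
\end{theorem}

This is a power saving whenever $\rk(\cW)\le q^{\delta n/2}$. Theorem \ref{thm:trace} is the version for general $(G,c)$. As in the earlier work, $q$ must be large in terms of $H$. We have not optimized the constants, and we do not treat unions of several conjugacy classes.

\vspace{.1in}
{\bf\noindent Proof overview.}
We must show that $h_i(n)=H_i(\Br_n;Z_n\otimes W)$ vanishes. Ellenberg--Shusterman \cite[Theorem 1.1.1]{ES} and Ma \cite{Ma} deduce vanishing in a linear range from vanishing on boundedly many strands for tensor powers of a braided vector space. Their theorems do not apply here, even for $W=\Q$, because $Z_n$ is not a tensor power and its restriction to $\Br_m$ has many invariant vectors. The group completion arguments of Landesman--Levy are also unavailable, since we cannot let $n$ tend to infinity.

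Instead we build two complexes of braid group modules that are exact in a range and do not depend on $W$. Adding a branch point with monodromy $y\in c$ gives a map $h_i(n-1)\to h_i(n)$. Assuming vanishing in lower degrees, the first complex shows that $h_i(n)$ is generated by the images of the differences $y-y'$. The second shows that it is generated by the image of a power of any prescribed $y$. Disjointness makes these two statements incompatible unless $h_i(n)=0$.

The first complex is a two-sided form of the Koszul complex of \cite{EVW}, modeled on the descriptions of bar constructions in \cite{RW,LL1}. Its exactness rests on a braided counterpart of the averaging argument of Etingof--Gra\~na \cite{EG} for rack cohomology. The second is a complex of discs with prescribed monodromy. We study it by surgery in the style of Hatcher \cite{Hat}, replacing one vertex at a time as in \cite{BFMWZ}.

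\section{Notation and background}

This section collects the three known results used in the topological part of the paper, and introduces the modules we will work with.

\begin{convention}
Let $A=\Z[1/|G|]$. Unadorned tensor products are over $A$. Let $d$ be the order of the elements of $c$, and let $\ell$ be the maximal length of a chain of subgroups of $G$. We write $x^y=y^{-1}xy$, and we write tuples as words. Let
\[
u=\frac1{|c|}\sum_{y\in c}y\in A[c],
\]
and let $E\subset A[c]$ be the span of the differences $y-y'$. Then $A[c]=Au\oplus E$.
\end{convention}

\begin{definition}
Let $\Lambda$ be the group with a generator $[y]$ for each $y\in c$ and relations $[x][y][x]^{-1}=[xyx^{-1}]$. Give each generator degree one, and let $\Lambda_n$ be the set of elements of degree $n$. A word $x\in c^n$ has a class $[x]\in\Lambda_n$, which depends only on its braid orbit.
\end{definition}

\begin{lemma}\label{lem:Lambda}
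The group $\Lambda_0$ is generated by the elements $[y]^{-1}[y']$. It is finite, its order is invertible in $A$, and it acts transitively on $c$.
\end{lemma}

\begin{proof}
These elements generate a normal subgroup modulo which all generators of $\Lambda$ coincide, so they generate $\Lambda_0$. They are commutators because $c$ is a single conjugacy class. Hence $\Lambda_0=[\Lambda,\Lambda]$. The kernel of $\Lambda\to G$ is central, so by Schur's theorem $[\Lambda,\Lambda]$ is finite of exponent dividing $|G|$. Transitivity holds because $\Lambda=\langle[y]\rangle\Lambda_0$ and $[y]$ fixes $y$.
\end{proof}

Part (a) of the next theorem is the Conway--Parker theorem, in the form due to Ellenberg--Venkatesh--Westerland; see Wood \cite[Theorem 3.1]{Wood}. Part (b) is due to Shusterman \cite[Theorem 2.4]{Shu}.

\begin{theorem}\label{thm:CP}
There is an integer $n_0$ such that the following hold for all $n\ge n_0$.
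\begin{enumerate}
\item[(a)] The map $x\mapsto[x]$ is a bijection $c^n_\gen/\Br_n\to\Lambda_n$.
\item[(b)] The groups $\PBr_n$ and $\Br_n$ have the same orbits on $c^n_\gen$.
\end{enumerate}
\end{theorem}

\begin{notation}\label{not:constants}
Fix such an $n_0$ with $n_0\ge\ell$. Put $N=2d|c|+n_0$ and $C=2N$.
\end{notation}

Consider a disc with $r$ punctures and a base point on its boundary. Its \emph{arc complex} has a simplex for each isotopy class of systems of arcs from the base point to distinct punctures, disjoint away from the base point. For $r\ge1$ it is contractible, by Damiolini \cite[Theorem 2.48]{Dam}; see also Hatcher--Vogtmann \cite[Proposition 3.2]{HV}. We need this fact in algebraic form. For $1\le j\le p$ put
\[
\beta_{a,j}=\sigma_{a+j-1}\cdots\sigma_{a+2}\sigma_{a+1},\qquad
\gamma_{a,j,p}=\sigma_{a+j}\sigma_{a+j+1}\cdots\sigma_{a+p-1}.
\]
Empty products are trivial. Define two complexes $T^-_r$ and $T^+_r$, each with $A[\Br_r/\Br_{r-p}]$ in degree $p$ for $0\le p\le r$. In $T_r^-$, the subgroup $\Br_{r-p}$ braids the first $r-p$ strands, and the $j$th face is $g\mapsto g\beta_{r-p,j}$. In $T^+_r$, it braids the last $r-p$ strands, and the $j$th face is $g\mapsto g\gamma_{0,j,p}$. The differential is the alternating sum of the faces. Each is the augmented chain complex of the arc complex, graded by the number of arcs.

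\begin{theorem}[Damiolini]\label{thm:arc}
The complexes $T_r^-$ and $T_r^+$ are acyclic for $r\ge1$.
\end{theorem}

\begin{definition}
A \emph{$c$-module} $M$ is a sequence of $A[\Br_n]$-modules $M_n$, $n\geq 0$, each free over $A$, together with $\Br_n$-equivariant linear maps $M_n\to M_{n+1}$, $v\mapsto vy$, for $y\in c$. We require
\[
\sigma_{n+1}(vyz)=v\,(yzy^{-1})\,y\qquad\text{for }v\in M_n\text{ and }y,z\in c.
\]
\end{definition}

\begin{example}
We will use the following $c$-modules.
\begin{enumerate}
\item Concatenation of words makes $R_n=A[c^n]$ a $c$-module. It has submodules $Z\subseteq V\subseteq R$, where $V_n=A[c^n_\gen]$. The quotient $V/Z$ is free on the braid orbits.
\item For a subgroup $S\le G$, let $R^S_n=A[(c\cap S)^n]$, with letters outside $S$ acting by zero. Let $V^S\subseteq R^S$ be the span of the words that generate $S$.
\item Let $P$ be a $\Z$-graded right $A[\Lambda]$-module that is free over $A$. Its graded pieces $P_n$, $n\ge0$, form a $c$-module with trivial braid actions. Examples are $A[\Lambda]$ and $U=A[\Lambda/\Lambda_0]$, for which $U_n=A$.
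\end{enumerate}
\end{example}

\section{A two-sided Koszul complex}

In this section we attach a chain complex of $\Br_n$-modules to each $c$-module, and compute its homology for the module $V$. One should picture a vertical line in the plane that passes through $p$ of the $n$ points, with $a$ points on its left and $b$ on its right. Points on the line carry labels in $c$. A point that moves off to the left acts on the module, while a point that moves off to the right loses its label.

\begin{definition}
For a $c$-module $M$, let $K(M)_n$ be the complex whose term in degree $p$ is
\[
\bigoplus_{a+p+b=n}A[\Br_n]\otimes_{A[\Br_a\times\Br_b]}\bigl(M_a\otimes A[c^p]\bigr).
\]
Here $\Br_a$ braids the first $a$ strands and acts on $M_a$, and $\Br_b$ braids the last $b$ strands and acts trivially. The faces are
\begin{align*}
\partial_j^-[g;\,v;\,y_1,\dots,y_p]&=[g\beta_{a,j};\ vy_j;\ y_1^{y_j},\dots,y_{j-1}^{y_j},y_{j+1},\dots,y_p],\\
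\partial_j^+[g;\,v;\,y_1,\dots,y_p]&=[g\gamma_{a,j,p};\ v;\ y_1,\dots,y_{j-1},y_{j+1},\dots,y_p].
\end{align*}
The first raises $a$ by one and the second raises $b$ by one. The differential is $\sum_j(-1)^j(\partial_j^+-\partial_j^-)$. Let $K^-(M)_n$ be the quotient complex formed by the summands with $b=0$.
\end{definition}

The faces are well defined because $\beta_{a,j}$ and $\gamma_{a,j,p}$ commute with $\Br_a\times\Br_b$. The differential squares to zero because $\partial_i^\epsilon\partial_j^\eta=\partial_{j-1}^\eta\partial_i^\epsilon$ for $i<j$ and all signs $\epsilon,\eta$. To check this, note first that both sides leave the same labels on the line. Each side multiplies $g$ by a positive braid in which any two strands cross at most once, and such a braid is determined by its permutation. If $\epsilon\ne\eta$, the two permutations agree. If $\epsilon=\eta$, the two departing strands arrive in opposite orders, so the braids differ by the Artin generator that exchanges them. For $\epsilon=+$ this generator acts trivially. For $\epsilon=-$ it carries $v\,y_j\,y_i^{y_j}$ to $v\,y_i\,y_j$, as required.

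The functors $K$ and $K^-$ are exact. We will repeatedly filter these complexes until the only surviving faces are the $\partial^-_j$ on an initial segment of the word and the $\partial^+_j$ on a final segment. The graded pieces will then be direct sums of complexes
\begin{equation}\label{eq:frozen}
\Ind_{\Br_r\times\Br_{r'}}^{\Br_n}\bigl(T_r^-\otimes F\otimes T_{r'}^+\bigr)[f],\qquad r+f+r'=n,
\end{equation}
up to the signs of the differentials on the factors. Here $f$ is the number of letters between the two segments, $[f]$ raises degrees by $f$, and $F$ is free over $A$ and concentrated in degree zero. By Theorem \ref{thm:arc}, the complex \eqref{eq:frozen} is acyclic unless $r=r'=0$. \emph{Its homology is therefore concentrated in degree $n$.}

\begin{lemma}\label{lem:J}
There are $A$-free $\Br_r$-modules $J_r$, with $J_0=A$ and $J_1=E$, such that the homology of $K(M)_n$ is naturally that of a complex $J(M)_n$ with
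\[
\Ind_{\Br_{n-r}\times\Br_r}^{\Br_n}(M_{n-r}\otimes J_r)
\]
in degree $r$. The differential from degree one to degree zero is induced by the multiplication $M_{n-1}\otimes E\to M_n$.
\end{lemma}

\begin{proof}
Filter by $r=p+b$. The $r$th graded piece is induced from $M_{n-r}\otimes K^+_r$, where $K_r^+$ has $A[\Br_r/\Br_{r-p}]\otimes A[c^p]$ in degree $p$ and has only the faces $\partial^+_j$.

Fix $y\in c$. Write each word as $w\,y\cdots y$ with $w$ as short as possible, and filter $K_r^+$ by the length $f$ of $w$. Deleting a letter of $w$ lowers $f$. So the graded pieces are sums of complexes induced from $T^+_{r-f}[f]$, and $K_r^+$ has homology only in its top degree $r$. Call this homology $J_r$. It is a submodule of a free $A$-module, hence free. The spectral sequence of the first filtration now has a single nonzero row, which is $J(M)_n$. Finally, $J_1$ is the kernel of $A[c]\to A$.
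\end{proof}

Summing coefficients in degree zero defines an augmentation $K(M)_n\to A$ for $M=R$, $V$, $V/Z$, $A[\Lambda]$ and $U$. These augmentations commute with the natural maps between the modules.

\begin{lemma}\label{lem:free}
The complex $K^-(R)_n$ is acyclic for $n\ge1$. The augmentation $K(R)_n\to A$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The formula
\begin{equation}\label{eq:untwist}
[g;\,v;\,y_1,\dots,y_p]\longmapsto g\otimes g(vy_1\cdots y_p)
\end{equation}
defines an isomorphism $K^-(R)_n\cong T_n^-\otimes A[c^n]$, which proves the first claim. Now filter $K(R)_n$ by $b$. The graded pieces are induced from $K^-(R)_{n-b}$. Only the subcomplex $b=n$ contributes, and it is a copy of $A$ in degree zero.
\end{proof}

\begin{lemma}\label{lem:subgroup}
Let $S$ be a proper subgroup of $G$. Then $K(R^S)_n$ and $K^-(R^S)_n$ have homology only in degree $n$.
\end{lemma}

\begin{proof}
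Choose $y\in c\setminus S$. Let $\mathcal F_f$ be the span of the generators whose word on the line can be written as $w_0\,w\,y\cdots y$, where all letters of $w_0$ lie in $S$ and $w$ has length at most $f$. The faces $\partial^+_j$ delete a letter, so they preserve $\mathcal F_f$. The face $\partial_j^-$ vanishes unless $y_j\in S$, in which case it conjugates the earlier letters by an element of $S$. So it too preserves $\mathcal F_f$. Both faces at a letter of $w$ map into $\mathcal F_{f-1}$.

In $\mathcal F_f/\mathcal F_{f-1}$ the factorization of a word is unique. Filter again by $r'$, the sum of $b$ and the length of the final run of $y$'s. The face $\partial^+$ at a letter of $w_0$ raises $r'$. What remains are the faces $\partial^-$ on $w_0$ and $\partial^+$ on the final run, and none of these changes $w$. Applying \eqref{eq:untwist} to words in $c\cap S$ shows that the graded pieces have the form \eqref{eq:frozen}.

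For $K^-(R^S)_n$, use factorizations $w_0\,w$. This gives pieces of the form \eqref{eq:frozen} with $r'=0$.
\end{proof}

\begin{proposition}\label{prop:V}
For $i<n-\ell$, we have $H_i(K^-(V)_n)=0$, and the augmentation $K(V)_n\to A$ is an isomorphism on $H_i$.
\end{proposition}

\begin{proof}
Filter words by the order of the subgroup they generate. This gives a filtration of $R^S/V^S$ whose quotients are sums of modules $V^{S'}$ with $S'<S$. Let $\ell(S)$ be the maximal length of a chain of subgroups of $S$. By Lemma \ref{lem:subgroup}, induction and the long exact sequence, $K(V^S)_n$ and $K^-(V^S)_n$ have no homology below degree $n-\ell(S)$ when $S\ne G$. Hence $K(R/V)_n$ and $K^-(R/V)_n$ have no homology below degree $n-\ell+1$. Now apply Lemma \ref{lem:free}.
\end{proof}

\section{Exactness for the reduced Hurwitz representation}

We next show that $K(Z)_n$ is exact in a range. The main step is to compute the homology of $K(A[\Lambda])_n$. This is where we average over a finite group.

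\begin{lemma}\label{lem:average}
Let $P$ be a graded right $A[\Lambda]$-module, free over $A$, with $P^{\Lambda_0}=0$. Then $K(P)_n$ has homology only in degree $n$.
\end{lemma}

\begin{proof}
Let $\Lambda$ act diagonally on $L_p=P\otimes A[c]^{\otimes p}$, using conjugation on $A[c]$. We also write $\partial_j^\pm\colon L_p\to L_{p-1}$ for the effect of the faces on labels. Thus $\partial_j^-$ lets the $j$th letter act on all the factors before it, and $\partial_j^+$ deletes that letter.

The multiplication $P\otimes E\to P$ is $\Lambda$-equivariant. By Lemma \ref{lem:Lambda} its cokernel is $P_{\Lambda_0}\cong P^{\Lambda_0}=0$. By averaging, $P_{-1}\otimes E\to P_0$ has a $\Lambda_0$-equivariant section. Since $P$ is induced from $P_0$, this extends to a $\Lambda$-equivariant section $P\to P\otimes E$. Applying the section to the factor $P$ gives maps $s\colon L_p\to L_{p+1}$ with
\[
\partial_1^-s=\mathrm{id},\qquad \partial_1^+s=0,\qquad \partial^\pm_{j+1}s=s\,\partial_j^\pm.
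\]
The last identity uses equivariance. Appending $u$ gives maps $t\colon L_p\to L_{p+1}$ that commute with $s$ and satisfy
\[
\partial_{p+1}^+t=\mathrm{id},\qquad \partial_j^\pm t=t\,\partial_j^\pm\quad(j\le p).
\]
The remaining composite $\partial^-_{p+1}t$ is the diagonal action of $u$ on $L_p$. It commutes with $s$ and $t$.

Put $Q_0=F_0=P$. For $p\ge1$, put $Q_p=\ker\partial_p^+\subseteq L_p$ and $F_p=Q_p\cap\ker\partial_1^-$. Then $L_p=Q_p\oplus tL_{p-1}$. Since $sQ_{p-1}\subseteq Q_p$ and $\partial_1^-Q_p\subseteq Q_{p-1}$, we also have $Q_p=F_p\oplus sQ_{p-1}$. Therefore
\[
L_p=\bigoplus_{i+f+j=p}s^it^jF_f.
\]
The summands with $f\le f_0$ together span the modules $s^it^jL_f$ with $f\le f_0$. By the identities above, they define a subcomplex of $K(P)_n$, and the faces at the middle $f$ letters lower $f$.

Filter each graded piece again by $r=a+i$. The face $\partial^-$ at one of the last $j$ letters raises $r$. The face $\partial^+$ at one of the first $i$ letters is zero. What remains are the faces $\partial^-$ at the first $i$ letters, which send $s^it^jx$ to $s^{i-1}t^jx$, and the faces $\partial^+$ at the last $j$ letters, which send it to $s^it^{j-1}x$. So the graded pieces have the form \eqref{eq:frozen}, where $F$ is the part of $F_f$ whose first factor lies in $P_r$.
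\end{proof}

\begin{lemma}\label{lem:groupring}
The augmentation $K(A[\Lambda])_n\to A$ is an isomorphism on $H_i$ for $i<n$.
\end{lemma}

\begin{proof}
The kernel of $A[\Lambda]\to U$ has no $\Lambda_0$-invariants. By Lemma \ref{lem:average}, it suffices to treat $K(U)_n$. The labels $u^{\otimes p}$ span a subcomplex of $K(U)_n$. It is the complex $K(R)_n$ for a one-element conjugacy class, so its augmentation is a quasi-isomorphism by the proof of Lemma \ref{lem:free}.

A complement is spanned by the labels in $u^{\otimes(f-1)}\otimes E\otimes A[c]^{\otimes(p-f)}$ for $f\ge1$. The faces at the first $f-1$ letters lower $f$. Both faces at the $f$th letter vanish, because all elements of $c$ act in the same way on the preceding factors. The later faces preserve $f$. So the complement is a subcomplex, filtered by $f$.

We claim that its $f$th graded piece is
\[
\Ind_{\Br_{n-f}}^{\Br_n}K(U\otimes E)_{n-f}\,[f],
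\]
where $\Br_{n-f}$ braids the last $n-f$ strands. The labels and their faces visibly match. To match the braids, we move the first $f$ points on the line to the far left. Explicitly, set $\chi_0=1$ and $\chi_{a+1}=(\sigma_{a+f}\cdots\sigma_{a+1})^{-1}\chi_a$. Then
\[
\chi_a^{-1}\sigma_i\chi_a=\sigma_{i+f}\quad(i<a),\qquad \beta_{a,f+j}\,\chi_{a+1}=\chi_a\,\beta_{a+f,j},
\]
and $\chi_a$ commutes with the braids on strands beyond $a+f$. Thus $g\mapsto g\chi_a$ gives the claimed isomorphism.

Since $\Lambda_0$ is transitive on $c$, the module $U\otimes E$ has no $\Lambda_0$-invariants. By Lemma \ref{lem:average}, each graded piece has homology only in degree $n$.
\end{proof}

\begin{theorem}\label{thm:first}
If $n\ge i+n_0+2$, then $J(Z)_n$ is exact in degrees at most $i$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:CP}(a), the map $(V/Z)_a\to A[\Lambda_a]$ is an isomorphism for $a\ge n_0$. By Lemma \ref{lem:J}, the map $K(V/Z)_n\to K(A[\Lambda])_n$ is therefore an isomorphism on $H_j$ for $j<n-n_0$. Recall that $n_0\ge\ell$. Proposition \ref{prop:V} and Lemma \ref{lem:groupring} now show that $K(V)_n\to K(V/Z)_n$ is an isomorphism on $H_j$ for $j<n-n_0$. The long exact sequence gives $H_j(K(Z)_n)=0$ for $j+1<n-n_0$.
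\end{proof}

\section{A complex of discs with prescribed monodromy}

The second complex comes from a connectivity theorem, which we prove in this section. Fix $y\in c$.

\begin{definition}
A \emph{marked disc} is an oriented closed disc $D$ with the following data: finitely many punctures in its interior, a finite nonempty set of base points on its boundary, and a connected principal $G$-bundle over the complement of the punctures. The bundle is trivialized over the base points, and its monodromy around each puncture lies in $c$. A subsurface is \emph{full} if the bundle is connected over it.

A \emph{$y$-disc} is a closed disc $Y\subset D$ that meets $\partial D$ in a single base point, contains exactly $d$ punctures, and has monodromy $(y,\dots,y)$ along a standard system of loops in $Y$ at that base point. Let $\cX(D)$ be the simplicial complex whose simplices are the isotopy classes of systems of $y$-discs that are disjoint away from the base points and have full complement. Let $\cC_*(D)$ be its augmented chain complex over $A$, graded by the number of discs. Thus $\cC_0(D)=A$.
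\end{definition}

Suppose we cut a marked disc along a system of arcs or discs attached to its boundary, and the complement is full. The result is again a marked disc, in which a base point may have split into several. As usual, systems in the cut disc are isotopic there if and only if they are isotopic in $D$.

\begin{theorem}\label{thm:discs}
If a marked disc $D$ has $n\ge 2d|c|\,j+d|c|+\ell$ punctures, then $H_j(\cC_*(D))=0$.
\end{theorem}

\begin{proof}
We use induction on $j$, for all marked discs at once. There is nothing to prove for $j<0$.

\smallskip
\noindent{\bf Step 1: Moving cycles off many punctures.}
Choose an auxiliary point on $\partial D$ that is not a base point. Consider pairs $(\rho,\tau)$ up to isotopy, where $\rho$ is a system of $y$-discs and $\tau$ is a system of arcs from the auxiliary point to distinct punctures. We require that they be disjoint and that the complement of their union be full. Either system may be empty. These pairs form a basis of a double complex, bigraded by $|\rho|$ and $|\tau|$.

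Fix $\rho$. By \eqref{eq:untwist}, the complex spanned by the systems $\tau$ is the summand of $K^-(V)_{n-d|\rho|}$ corresponding to the given bundle on $D\setminus\rho$. By Proposition \ref{prop:V}, it has no homology below degree $n-d|\rho|-\ell$. Since $n>dj+\ell$, the total complex has no homology in degree $j$.

The other spectral sequence has
\[
E^1_{r,q}=\bigoplus_{|\tau|=r}H_q(\cC_*(D\setminus\tau)).
\]
By induction, $E^1_{r,j+1-r}=0$ for $r\ge2$. So $E^1_{1,j}\to E^1_{0,j}$ is onto. In other words, $H_j(\cC_*(D))$ is spanned by classes that come from the complement of a single arc.

This argument needs only $n\ge2d|c|j+\ell+1$. We may therefore apply it $d|c|$ times in succession, each time taking the auxiliary point on the newly created part of the boundary. Thus $H_j(\cC_*(D))$ is spanned by cycles $z\in\cC_j(D\setminus D_0)$, where $D_0$ is a disc containing $d|c|$ punctures and $D\setminus D_0$ is full. We fix such a cycle $z$ and show that it is a boundary.

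\smallskip
\noindent{\bf Step 2: Finding a cone point.}
Some element of $c$ occurs at least $d$ times in the monodromy word of $D_0$. Braid moves bring these occurrences together without changing them. Hence the interior of $D_0$ contains a disc $B$ with $d$ punctures and constant monodromy word. The monodromy around $\partial B$ is trivial. So the bundle on $D\setminus B$ extends over the disc $\widehat D$ obtained by erasing the punctures of $B$. For the same reason, cutting a subsurface of $D\setminus B$ along an arc from $\partial B$ to the rest of its boundary does not affect fullness.

Choose representatives for the finitely many vertices of $z$ so that each simplex of $z$ is realized by disjoint discs. Geodesic representatives have this property. Let $\widetilde\cX$ be the complex whose vertices are actual $y$-discs in $D\setminus B$, rather than isotopy classes. Its simplices are the systems $\rho$ of disjoint discs such that $D\setminus(\rho\cup B)$ is full. There is a simplicial map $\widetilde\cX\to\cX(D)$, and we have lifted $z$ to a cycle of $\widetilde\cX$.

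Take a boundary point close to one of the base points, and join it to $B$ by an embedded arc $\alpha$ that avoids the punctures. Thicken $\alpha\cup B$ and extend it along the boundary to the base point. This gives a disc $Y_0$ with constant monodromy word. Dragging $B$ around a loop in $\widehat D$ replaces $\alpha$ by another embedded arc, and conjugates this word by the monodromy of the loop. The bundle on $\widehat D$ is connected and $c$ is a single conjugacy class. So we can choose $\alpha$ such that $Y_0$ is a $y$-disc. We also make $\alpha$ transverse to the boundaries of the discs in $z$.

If $\alpha$ misses all these discs, then $z$ lies in the link of $Y_0$ in $\cX(D)$, and so it is a boundary.

\smallskip
\noindent{\bf Step 3: Removing intersections.}
Otherwise, travel along $\alpha$ starting from $B$, and let $Y$ be a disc of $z$ that is met first. Let $\omega$ be the part of $\alpha$ from $B$ to the point where $\alpha$ first leaves $Y$. Push the strip of $Y$ surrounding $\omega\cap Y$ along $\omega$ and across $B$. This produces a disc $Y'$ that is disjoint from $B$ and meets $\alpha$ in one fewer interval.

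The discs $Y$ and $Y'$ are isotopic in $\widehat D$, by an isotopy supported near $\omega\cup B$. So $Y'$ is a $y$-disc. By the choice of $Y$, every disc that shares a simplex of $z$ with $Y$ misses $\omega\cup B$. It follows that replacing $Y$ by $Y'$ in a simplex of $z$ gives another simplex of $\widetilde\cX$. Write $z=Y*w+z_1$, where $z_1$ does not involve $Y$. Then $w$ is a cycle, and so is $z'=Y'*w+z_1$.

Let $D_1$ be a thin neighborhood of $Y\cup\omega\cup B$ that contains $Y'$ and misses the discs of $w$ away from the base point. It is a disc with $2d$ punctures. By the remark on cutting in Step 2, the complement $D\setminus D_1$ is full, and $w$ defines a cycle in $\cC_{j-1}(D\setminus D_1)$. This marked disc has $n-2d$ punctures, so by induction $w$ is the boundary of a chain $w'$ there. The boundary of $Y*w'-Y'*w'$ is $z'-z$. Thus $z$ and $z'$ are homologous in $\cC_*(D)$.

The total number of intervals in which the discs meet $\alpha$ has decreased. After finitely many repetitions we reach the situation at the end of Step 2.
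\end{proof}

\begin{corollary}\label{cor:second}
Let $y\in c$ and $n\ge N(i+2)$. There is a complex of $\Br_n$-modules, exact in degrees at most $i$, with
\[
\Ind_{\Br_{n-dr}\times\Br_{dr}}^{\Br_n}\bigl(Z_{n-dr}\otimes A[\Br_{dr}/(\Br_d)^r]\bigr)
\]
in degree $r$ for $0\le r\le i+1$. The differential from degree one to degree zero is induced by multiplication by the word $y\cdots y$ of length $d$.
\end{corollary}

\begin{proof}
Take a disc with $n$ punctures and one base point, and view $\Br_n$ as its mapping class group. Each $x\in c^n_\gen$ makes it a marked disc $D_x$. The discs in a system are ordered by their positions at the base point. The group $\Br_n$ acts transitively on the isotopy classes of systems of $r$ discs with $d$ punctures each, with stabilizer $\Gamma_r=\Br_{n-dr}\times(\Br_d)^r$. The standard system is a simplex of $\cX(D_x)$ exactly when $x$ consists of a generating word followed by $dr$ copies of $y$. Hence
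\[
\bigoplus_x\cC_r(D_x)\cong\Ind_{\Gamma_r}^{\Br_n}V_{n-dr}.
\]
Let $\cC'_*$ be the corresponding complex for the group $\langle y\rangle$ and the class $\{y\}$. For $dr<n$ we have $\cC'_r=A[\Br_n/\Gamma_r]$. Remembering only $[x]$ and the underlying discs gives a chain map
\[
\bigoplus_x\cC_*(D_x)\longrightarrow A[\Lambda_n]\otimes\cC'_*.
\]
In degree $r$ it is induced from the map $V_{n-dr}\to A[\Lambda_n]$ that sends a word $x'$ to $[x'][y]^{dr}$. For $r\le i+2$ we have $n-dr\ge n_0$. So this map is onto with kernel $Z_{n-dr}$, by Theorem \ref{thm:CP}(a). By Theorem \ref{thm:discs}, both complexes are exact in degrees at most $i+1$. The kernel is the required complex.
\end{proof}

\section{Vanishing with disjoint coefficients}

We now combine the two complexes to prove the topological results of the introduction.

\begin{notation}
Fix a $\bK[\Br_n]$-module $W$. For $k\le n$, let $\Br_k$ braid the first $k$ strands and put
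\[
h_i(k)=H_i(\Br_k;Z_k\otimes W).
\]
A word $x\in c^r$ induces a map $h_i(k)\to h_i(k+r)$, written $z\mapsto zx$. The classes of words grade $Z_k$, and hence $h_i(k)$, by the set $\Lambda_k$.
\end{notation}

\begin{lemma}\label{lem:generation}
Let $k\le n$ and $g\ge1$. Let $P_*$ be a nonnegatively graded complex of $\Br_k$-modules that is exact in degrees at most $i$. Suppose that
\[
P_r=\Ind_{\Br_{k-gr}\times\Br_{gr}}^{\Br_k}(Z_{k-gr}\otimes F_r)\qquad(0\le r\le i+1),
\]
where each $F_r$ is an $A$-free $\Br_{gr}$-module and $F_0=A$. Suppose also that $h_q(k-gr)=0$ whenever $r\ge1$, $0\le q<i$ and $q+r\le i+1$. Then the map $h_i(k-g)\otimes F_1\to h_i(k)$ induced by the differential is onto.
\end{lemma}

\begin{proof}
The terms are free over $A$, so $P_*\otimes W$ is also exact in degrees at most $i$. By Shapiro's lemma, its hyperhomology spectral sequence has
\[
E^1_{r,q}=H_q(\Br_{k-gr}\times\Br_{gr};Z_{k-gr}\otimes F_r\otimes W)
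\]
for $r\le i+1$, and it converges to zero in total degree $i$. The Hochschild--Serre spectral sequence computes $E^1_{r,q}$ from the groups $H_{q-q'}(\Br_{gr};h_{q'}(k-gr)\otimes F_r)$ with $q'\le q$. Hence $E^1_{r,i+1-r}=0$ for $r\ge2$, which forces $E^1_{1,i}\to E^1_{0,i}=h_i(k)$ to be onto. It also shows that $E^1_{1,i}$ is a quotient of $h_i(k-g)\otimes F_1$.
\end{proof}

The next lemma is the only place where disjointness is used.

\begin{lemma}\label{lem:kill}
Suppose that $W$ is disjoint from $(G,c)$ on $m$ strands, and let $m\le k\le n$. If $x,x'\in c^m_\gen$ lie in the same braid orbit, then $zx=zx'$ for all $z\in h_i(k-m)$.
\end{lemma}

\begin{proof}
Let $\Br_m$ braid the strands $k-m+1,\dots,k$. This embedding is conjugate in $\Br_n$ to the standard one, so the annihilator of $W$ is the ideal $\mathfrak a$ of Definition \ref{def:disjoint}. This copy of $\Br_m$ commutes with $\Br_{k-m}$. It therefore acts on $h_i(k-m)$ through its action on $W$, and $\mathfrak a$ acts by zero. Inner automorphisms act trivially on group homology, so the multiplication $h_i(k-m)\otimes Z_m\to h_i(k)$ factors through the $\Br_m$-coinvariants. These vanish by hypothesis.
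\end{proof}

\begin{theorem}\label{thm:vanishing}
Suppose that $W$ is disjoint from $(G,c)$ on $m$ strands, where $m\ge C$. Then $h_i(k)=0$ whenever $(m+C)(i+1)\le k\le n$.
\end{theorem}

\begin{proof}
We use induction on $i$. Assume the statement in all lower degrees, and let $(m+C)i+C\le k'\le n$. Then $k'\ge N(i+2)$, so Theorem \ref{thm:first} and Corollary \ref{cor:second} apply with $k'$ strands. Since $C\ge2d$, the inductive hypothesis gives the vanishing required in Lemma \ref{lem:generation} for both $g=1$ and $g=d$. We obtain
\begin{align}
h_i(k')&=h_i(k'-1)\,E,\label{eq:genE}\\
h_i(k')&=h_i(k'-d)\,y\cdots y\qquad\text{for every }y\in c.\label{eq:geny}
\end{align}

Now let $k\ge(m+C)(i+1)$ and put $k_1=k-m+1$. Both equations hold for all $k'$ with $k_1\le k'\le k$. Starting from $h_i(k)$, apply \eqref{eq:geny} once for each $y\in c$. This is possible because $m-1\ge d|c|$. Then apply \eqref{eq:genE} until $k_1$ strands remain. We find that $h_i(k)$ is spanned by products $z_1x$, where $z_1\in h_i(k_1)$ and $x\in c^{m-1}_\gen$. It remains to show that each such product is zero. We may assume that $z_1$ is homogeneous, of class $\gamma_1\in\Lambda_{k_1}$.

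Since $m-1\ge n_0$, Theorem \ref{thm:CP}(a) provides, for each $\gamma\in\Lambda_{k_1}$, a word $x_\gamma\in c^{m-1}_\gen$ with $\gamma[x_\gamma]=\gamma_1[x]$. We take $x_{\gamma_1}=x$. Define a linear map
\[
\varphi\colon h_i(k_1)\longrightarrow h_i(k),\qquad \varphi(z)=zx_\gamma\quad\text{for $z$ of class $\gamma$}.
\]
Let $z\in h_i(k_1-1)$ have class $\gamma'$. For $y\in c$, we have $\varphi(zy)=z\,y\,x_{\gamma'[y]}$. The words $y\,x_{\gamma'[y]}$ have length $m$ and generate $G$. They all have the class $(\gamma')^{-1}\gamma_1[x]$, so they lie in one braid orbit. By Lemma \ref{lem:kill}, the element $\varphi(zy)$ does not depend on $y$.

Thus $\varphi$ vanishes on $h_i(k_1-1)E$, which is all of $h_i(k_1)$ by \eqref{eq:genE}. In particular, $z_1x=\varphi(z_1)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The component $X$ corresponds to an orbit $\Omega\subseteq c^n_\gen$, and $H_*(X;W)=H_*(\Br_n;A[\Omega]\otimes W)$. The kernel of $A[\Omega]\to A$ is a direct summand of $Z_n$. The claim follows from the long exact sequence and Theorem \ref{thm:vanishing} in degrees $i$ and $i-1$.
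\end{proof}

\begin{lemma}\label{lem:criteria}
Let $W$ be a $\bK[\Br_n]$-module and let $C\le m\le n$.
\begin{enumerate}
\item[(a)] Suppose that $\bK$ is a field of characteristic zero and $W$ is finite dimensional. Then $W$ is disjoint from $(G,c)$ on $m$ strands if and only if $W$ and $Z_m\otimes\bK$ have no common composition factor as $\Br_m$-modules.
\item[(b)] If $W$ satisfies the hypothesis of Theorem \ref{thm:eigen}, then it is disjoint from $(G,c)$ on $m$ strands.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The algebra $\bK[\Br_m]/\mathfrak a$ is finite dimensional, and its simple modules are the composition factors of $W$. Every module over it has a finite filtration with semisimple quotients. Since coinvariants are right exact, it suffices to test simple modules $W'$. The dual of $H_0(\Br_m;Z_m\otimes W')$ is $\Hom_{\Br_m}(W',(Z_m\otimes\bK)^*)$. The claim follows because $Z_m\otimes\bK$ is semisimple and self-dual.

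(b) Let $\Phi(T)=1+T+\dots+T^{e-1}$, let $W'$ be a module annihilated by $\mathfrak a$, and let $\tau\in\Br_m$ be a conjugate of $\sigma_1^2$. Then $p(\tau)\in\mathfrak a$, so $\Phi(\tau)$ and $\Phi(\tau^{-1})$ are invertible on $W'$. On the other hand, $\Phi(\tau)(\tau-1)=\tau^e-1$ is zero on $V_m$. So in the coinvariants of $Z_m\otimes W'$ we have
\[
(\tau-1)v\otimes\Phi(\tau^{-1})w=\Phi(\tau)(\tau-1)v\otimes w=0\qquad(v\in V_m,\ w\in W').
\]
The elements $\tau$ generate $\PBr_m$. By Theorem \ref{thm:CP}(b), the elements $(\tau-1)v$ therefore span $Z_m$. Hence the coinvariants vanish.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{thm:eigen} and Corollaries \ref{cor:covers} and \ref{cor:ordered}]
Theorem \ref{thm:eigen} follows from Lemma \ref{lem:criteria}(b) and Theorem \ref{thm:main} with $m=C$.

For Corollary \ref{cor:covers}, let $W$ be the free $\bK$-module on the fiber of $Y$, and take $p(T)=T^k-1$. The ideal generated by $p$ and $\Phi$ contains $T^e-1$. Since $k$ is prime to $e$, it contains $T-1$, and hence the unit $\Phi(1)=e$. So Theorem \ref{thm:eigen} applies.

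Taking $Y=\OConf_n$ shows that the $\Sigma_n$-equivariant map $\OCHur_n\to\OConf_n\times\Lambda_n$ is an isomorphism on $H_i(-;\bK)$ in the stated range. This proves the first part of Corollary \ref{cor:ordered}, with $\nu=|\Lambda_0|$. The second part follows because $H_i(\OConf_n;\Q)$ is uniformly multiplicity stable for $n\ge4i$, by Church--Farb \cite[Theorem 4.1]{CF}.
\end{proof}

\section{Trace functions and class groups}\label{sec:arith}

We finish by deducing the arithmetic statements, using the point counting method of Ellenberg--Venkatesh--Westerland \cite[Sections 7 and 8]{EVW}.

From now on, $\Conf_n$ denotes the scheme of monic squarefree polynomials of degree $n$, and $\OConf_n$ denotes its ordered cover. Sheaves have coefficients in $\overline\Q_\lambda\cong\mathbb C$ for a prime $\lambda\nmid q$. The scheme $\OConf_n$ has a smooth compactification over $\Z$ whose boundary is a relative normal crossings divisor \cite[Lemma 7.6]{EVW}. We call a finite \'etale cover or a lisse sheaf on $\Conf_n$ over $\F_q$ \emph{tame} if its pullback to $\OConf_n$ is tamely ramified along this boundary.

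Let $\mathcal O$ be the ring of Witt vectors of $\overline\F_q$, embedded in $\mathbb C$. We use two standard facts. First, restriction is an equivalence from finite \'etale covers of $\OConf_n$ over $\mathcal O$ to tame covers over $\overline\F_q$; see \cite[Expos\'e XIII]{SGA1} and \cite[Appendix A]{LO}. Second, a lisse sheaf on $\OConf_n$ over $\mathcal O$ has the same cohomology on the two geometric fibers \cite[Expos\'e XIII, 2.1.11]{SGA7}. Both facts are compatible with the action of $\Sigma_n$. So a tame cover of $\Conf_n$ determines a $\Br_n$-set, and a tame sheaf $\cW$ determines a representation $W$ of $\Br_n$ with
\begin{equation}\label{eq:compare}
H^i(\Conf_{n,\overline\F_q};\cW)\cong H^i(\Br_n;W).
\end{equation}

\begin{theorem}\label{thm:trace}
Let $\pi\colon X\to\Conf_n$ be a tame finite \'etale cover over $\F_q$ whose $\Br_n$-set is a single orbit in $c^n_\gen$. Let $\cW$ be a tame lisse sheaf, pure of weight zero. Suppose that its representation $W$ is disjoint from $(G,c)$ on $m$ strands, where $m\ge C$. Then
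\[
\Bigl|\sum_{x\in X(\F_q)}t_\cW(\pi(x))-\sum_{f\in\Conf_n(\F_q)}t_\cW(f)\Bigr|
\le 2^{n}\deg(\pi)\rk(\cW)\;q^{\,n+\frac12-\frac{n}{2(m+C)}}.
\]
\end{theorem}

\begin{proof}
Write $\pi_*\overline\Q_\lambda=\overline\Q_\lambda\oplus\mathcal Z$. The difference of the two sums is the sum of the trace function of $\mathcal Z\otimes\cW$. By the Grothendieck--Lefschetz formula, it is the alternating sum of the traces of Frobenius on the groups $H_c^{2n-i}(\Conf_{n,\overline\F_q};\mathcal Z\otimes\cW)$.

By Poincar\'e duality and \eqref{eq:compare}, this group has the same dimension as $H_i(\Br_n;Z'\otimes W)$, where $Z'$ is the summand of $Z_n$ belonging to the orbit. By Theorem \ref{thm:vanishing}, it vanishes unless $i>\frac n{m+C}-1$. By Deligne \cite[Th\'eor\`eme 3.3.1]{Del}, its Frobenius eigenvalues have absolute value at most $q^{n-i/2}$. Finally, $\Br_n$ has a classifying space with $2^{n-1}$ cells, the Salvetti complex. So the sum of the dimensions of these groups is at most $2^{n-1}\deg(\pi)\rk(\cW)$.
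\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CL}]
We may assume $H\ne0$. Let $G=H\rtimes\{\pm1\}$ and let $c$ be the class of involutions. Then $|c|=|H|$, and $e$ divides $|H|$. By Lemma \ref{lem:criteria}(b), both $\cW$ and the constant sheaf are disjoint from $(G,c)$ on $C$ strands.

Since $n$ is odd, the class group of $\F_q[t,\sqrt f\,]$ is $\mathrm{Jac}_f(\F_q)$, where $\mathrm{Jac}_f$ is the Jacobian of the curve $y^2=f(t)$. Injective homomorphisms $H\to\mathrm{Jac}_f$ form a finite \'etale cover of $\Conf_n$ over $\Z[1/(2|H|)]$, which is therefore tame over $\F_q$. By duality for finite abelian groups, the fiber over $f$ has $M_H(f)$ rational points.

Over $\mathbb C$, after identifying $H$ with its dual, the fiber is the set of surjections from the first homology of the curve onto $H$. These correspond to the elements of $c^n_\gen$ up to conjugation by $H$; compare \cite[Section 8]{EVW}. The product of the entries of a tuple lies in $c$, on which $H$ acts simply transitively. So the fiber is the set of generating tuples with a fixed product. In particular, it is a union of braid orbits in $c^n_\gen$.

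Let $\nu_q$ be the number of geometric components of the cover that are defined over $\F_q$. The other components have no rational points. Apply Theorem \ref{thm:trace} with $m=C$ to each of the $\nu_q$ components, and divide by $|\Conf_n(\F_q)|\ge q^n/2$. This gives
\[
\bigl|\,\bE[M_H\,t_\cW]-\nu_q\,\bE[t_\cW]\,\bigr|\le2\,(2|H|)^n\rk(\cW)\,q^{\frac12-\frac n{4C}}.
\]
The same estimate for the constant sheaf compares $\bE[M_H]$ with $\nu_q$, and $|t_\cW|\le\rk(\cW)$. The quantity in the theorem is therefore at most $4(2|H|)^n\rk(\cW)q^{1/2-n/(4C)}$. We may take $\delta=1/(16C)$, $q_0=(8|H|)^{16C}$ and $n_1=4C$.
\end{proof}

\begin{example}
Consider tame sheaves on which the eigenvalues of $\sigma_1^2$ are roots of unity of order prime to $|H|$. This class is closed under sums, tensor products and exterior powers. It contains all representations of $\Sigma_n$, the first cohomology of the curve $y^2=f(t)$, and the Kummer sheaves of the discriminant of order prime to $|H|$. It also contains the permutation sheaves of Hurwitz covers for groups of order prime to $q|H|$. So Theorem \ref{thm:CL} gives a power saving against any fixed product of M\"obius and von Mangoldt functions, central values of the quadratic $L$-function of $f$, such characters of the discriminant, and such counts of covers. One needs only that $q$ be large in terms of $H$ and the chosen factors.
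\end{example}

\end{document}
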